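# Weil classes on abelian sixfolds and eightfolds from non-abelian covers of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weil classes are algebraic on every abelian eightfold of split Weil type for $\mathbb Q(\sqrt{-3})$, and on every abelian sixfold of Weil type, of any discriminant, for $\mathbb Q(\sqrt{-3})$ or $\mathbb Q(i)$. The main tool is a theorem valid for every finite group acting on a curve: the determinant of each isotypic part of $h^1$, as a motive, depends only on discrete data. We apply it to two families of covers of $\mathbb P^1$, built from the Coxeter–Todd lattice and from $E_8$.

## 1. Introduction

### The problem and previous results

Extending work of Bloch [Bl], Buchweitz and Flenner [BF] proved that the Chern character of a semiregular sheaf stays algebraic in any deformation in which it stays of Hodge type. Their target was Grothendieck's variational Hodge conjecture. Its classical test case is the following.

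Let $K\subset\mathbb C$ be an imaginary quadratic field, and let $A$ be a complex abelian variety of dimension $2n$ with $K\subset\operatorname{End}^0(A)$. One says that $A$ is of *Weil type* if both embeddings of $K$ have multiplicity $n$ on $H^{1,0}(A)$. Then
$$\textstyle\bigwedge_K^{2n}H^1(A,\mathbb Q)\subset H^{2n}(A,\mathbb Q)$$
consists of Hodge classes, the *Weil classes* [W].

A compatible polarization gives a Hermitian form of signature $(n,n)$. There are infinitely many possible discriminants, and each gives an $n^2$-dimensional family. The form is *split* if it has an isotropic subspace of dimension $n$. For $n\ge2$, the Weil classes of a very general member are not polynomials in divisor classes.

The best previous results are these.

* Schoen [S1, S2] constructed cycles on Prym varieties of cyclic covers. This gives the Weil classes on split sixfolds for $\mathbb Q(\sqrt{-3})$ and, by Koike [K], for $\mathbb Q(i)$. Patel and Zhang [PZ] extended the construction to abelian étale covers.
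* Markman [Ma] used the theorem of Buchweitz and Flenner to treat all fourfolds and all *split* sixfolds, for every $K$.
* OpenAI [O1] proved the Hodge conjecture for CM abelian varieties (see [Mi]), and [O2] treats all powers of split sixfolds. The CM case is not known to imply the general case [Mi, 2.3].

The preprint [O3] announced the split eightfold case for every $K$, which would contain Theorem A below. I understand it to be one of the three mirror-symmetry preprints withdrawn because of the sign error analysed in [LS]. I know of no valid earlier proof for a complete family of eightfolds, or for a complete non-split family of sixfolds.

### Results

**Theorem A.** *The Weil classes are algebraic on*

1. *every abelian eightfold of split Weil type for $\mathbb Q(\sqrt{-3})$;*
2. *every abelian sixfold of Weil type for $\mathbb Q(\sqrt{-3})$ or $\mathbb Q(i)$, whatever its discriminant.*

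**Corollary B.** *The Hodge conjecture holds for all powers of every abelian sixfold with endomorphism algebra $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$. It also holds for all powers of every eightfold of split Weil type with endomorphism algebra $\mathbb Q(\sqrt{-3})$.*

Let a finite group $G$ act faithfully on a smooth connected projective curve $Y$, and let $V$ be a complex representation of $G$. Put $h^1(Y,V)=(h^1(Y)\otimes V)^G$, a homological motive with complex coefficients.

**Theorem C.** *The motive $\det h^1(Y,V)$ is a tensor product of a Tate motive, rank one summands of motives of Fermat hypersurfaces, and duals of such summands. Up to isomorphism it depends only on $G$, $V$, the genus of $Y/G$, and the conjugacy classes of the local monodromies. If $G$ acts freely, it is a Tate motive.*

In particular, the variational Hodge conjecture holds for these determinant classes in every family of $G$-curves. No semiregularity is assumed.

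**Corollary D.** *Let $r$ be the largest dimension of an irreducible representation of $G$. If $Y\to C$ is a connected étale $G$-cover of a very general curve of genus at least $2r+2$, then the Hodge conjecture holds for all powers of $Y$. Using [O1], the same holds for a very general branched $G$-cover of a curve of genus greater than $\max(2r+1,r^2)$.*

Only the last sentence of Corollary D uses [O1]. I do not settle Weil classes for other fields, for non-split eightfolds, or in higher dimension.

### Method

Determinants are multiplicative, so Brauer induction reduces Theorem C to cyclic covers, where Schoen's cycles are available. This reduction is modelled on Deligne's treatment of the constants in functional equations [D1].

Non-abelian covers have more moduli. Schoen's cyclic étale covers give 12-dimensional families of eightfolds, while the period domain has dimension 16. We find a family whose periods fill an open set for $\mathbb Q(\sqrt{-3})$, and a family whose periods fill a hypersurface for $\mathbb Q(i)$. A hypersurface is enough to reach every sixfold.

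To compute these dimensions we degenerate to pairs of equal reflections, an idea used for $W(E_6)$-covers in [ADFIO]. Changing the discriminant by adding an abelian surface is a device from [S2].

## 2. Preliminaries

### Motives

Let $\mathcal M$ be the rigid tensor category of homological motives over $\mathbb C$, with complex coefficients, generated by motives of curves and closed under direct summands. It contains the motives of abelian varieties. It also contains those of Fermat hypersurfaces, which lie in the subcategory generated by Fermat curves [SK].

Homological and numerical equivalence agree on products of curves [Li], so $\mathcal M$ is semisimple [J]. Hence a nonzero morphism between objects of rank one is an isomorphism, and objects of rank one are invertible.

Let $M$ be a summand of $h^1$ of a curve or an abelian variety, with realization of dimension $d$. Write $\det M$ for the summand of $M^{\otimes d}$ whose realization is the top exterior power. Then
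$$\det(M\oplus M')\cong\det M\otimes\det M'.$$

A rational class in the complex span of cycle classes lies in their rational span. So complex coefficients suffice for proving algebraicity.

### Period domains

We recall the standard description of abelian varieties of Weil type ([vG, §5], [D2, §4]). For a $K$-vector space $H$, write $H_{\mathbb C}=H\otimes_K\mathbb C$. Sesquilinear forms are linear in the first variable.

Let $H$ have dimension $2n$ and carry a skew-Hermitian form $\langle\,,\rangle$ such that $i\langle\,,\rangle$ has signature $(n,n)$ on $H_{\mathbb C}$. Let $D(H)$ be the complex manifold of $n$-dimensional positive subspaces $F\subset H_{\mathbb C}$. It has dimension $n^2$.

The rule $H^{1,0}=F\oplus\overline{F^\perp}$ defines a polarized Hodge structure on $H$. It thus defines an abelian variety $A_F$ of Weil type, up to isogeny. Every abelian variety of Weil type arises in this way. For $\gamma$ in the rational unitary group $U(H)$, the varieties $A_F$ and $A_{\gamma F}$ are $K$-linearly isogenous.

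Multiplying by an imaginary element of $K$ turns skew-Hermitian forms into Hermitian ones. By Landherr's theorem, Hermitian forms are classified by signature and determinant modulo norms.

For $A$ of Weil type, let $h^1(A)_K$ be the summand of $h^1(A)$ on which $K$ acts through the inclusion $K\subset\mathbb C$. Put
$$\delta(A)=\big(\det h^1(A)_K\big)(n).$$
The complexified space of Weil classes is the sum of the realization of $\det h^1(A)_K$ and its complex conjugate. We therefore have:

* **(W1)** The Weil classes of $A$ are algebraic if and only if $\delta(A)\cong\mathbf 1$.
* **(W2)** $\delta$ is invariant under $K$-linear isogenies, and $\delta(A\times B)\cong\delta(A)\otimes\delta(B)$.
* **(W3)** $\delta(B)\cong\mathbf 1$ if $\dim B=2$, by the Lefschetz $(1,1)$ theorem.

## 3. The determinant theorem

### Fermat motives

Let $\zeta=(\zeta_1,\dots,\zeta_s)$ be roots of unity, all different from $1$, with product $1$. Let $m$ be the least common multiple of their orders. Put
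$$B=\Big\{[x]\in\mathbb P^{s-1}:\ \sum x_j=0,\ \prod x_j\ne0\Big\}.$$
Let $\mathcal K_\zeta$ be the restriction to $B$ of the rank one local system on $\mathbb G_m^s/\mathbb G_m$ with monodromy $\zeta_j$ around $x_j=0$.

The Fermat hypersurface $X=\{\sum y_j^m=0\}$ has an open subset $X^\circ$ that covers $B$ through $x_j=y_j^m$. This cover trivializes $\mathcal K_\zeta$. So $H^*(B,\mathcal K_\zeta^{-1})$ is the eigenspace $H^*(X^\circ)_\psi$ of a character $\psi$ of $\mu_m^s$ that is nontrivial on every factor.

Each stratum of $X\setminus X^\circ$ is fixed pointwise by one of the factors. It follows that $H^*(X)_\psi\to H^*(X^\circ)_\psi$ is an isomorphism. This space has dimension one and lies in degree $s-2$ [D2, §7]. Let $\Phi_\zeta=h(X)_\psi$.

### Local systems of rank one

Let $C$ be a smooth connected projective curve of genus $g$. Let $\Sigma\subset C$ consist of $s\ge0$ points, and put $U=C\setminus\Sigma$. Let $L$ be a rank one local system of finite order on $U$, with monodromy $\zeta_j\ne1$ around the $j$-th point.

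Let $\widetilde C\to C$ be the associated cyclic cover, and let $\widetilde U$ be the preimage of $U$. Write $h^1(C,L)$ for the eigen-summand of $h^1(\widetilde C)$ corresponding to $L$.

The next proposition is a form of Schoen's construction [S1]. The argument with generalized Jacobians goes back to Deligne's 1974 letter to Serre; see [PZ] for the étale case.

**Proposition 3.1.**
$$\det h^1(C,L)\cong\begin{cases}\mathbf 1(-g)&\text{if $L$ is trivial,}\\ \mathbf 1(1-g)&\text{if $L$ is nontrivial and }s=0,\\ \Phi_\zeta^\vee(2-g-s)&\text{if }s>0.\end{cases}$$

*Proof.* If $L$ is trivial, use the $g$-th power of the intersection form.

Assume $L$ is nontrivial. Then $H^i_c(U,L)=0$ for $i\ne1$. The space $H^1_c(U,L)$ is the realization of $h^1(C,L)$ and has dimension $d=2g-2+s$. The case $d=0$ is immediate, so assume $d>0$.

The local system $L^{\boxtimes d}$ descends to a local system $L^{(d)}$ on the symmetric product $U^{(d)}$. By the Künneth formula,
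$$H^d_c(U^{(d)},L^{(d)})=\textstyle\bigwedge^dH^1_c(U,L).$$
Let $\xi$ generate this line.

*Step 1: $\xi$ is nonzero on the canonical system.* Let $J$ parametrize line bundles $M$ of degree $d$ on $C$ together with a trivialization of $M|_\Sigma$. It is a torsor under the generalized Jacobian. Let
$$a:U^{(d)}\to J,\qquad D\mapsto(\mathcal O(D),1).$$
The Abel–Jacobi map identifies $H_1(U,\mathbb Z)$ with $H_1(J,\mathbb Z)$ [Se, Ch. V]. Hence $L^{(d)}=a^*L_J$ for a nontrivial rank one local system $L_J$. Since $J$ is homeomorphic to a product of circles and lines, $H_c^*(J,L_J)=0$.

Let $T\subset J$ be the closed locus where $M\cong K_C(\Sigma)$, and put $P=a^{-1}(T)$. Outside $T$, the bundle $M(-\Sigma)$ has degree $2g-2$ and is not canonical. So it has $h^1=0$ and $h^0=g-1$. We claim that
$$H^d_c(U^{(d)}\setminus P,L^{(d)})=0.\tag{3.1}$$

Suppose $s>0$. The fibre of $a$ over a trivialized bundle is the set of its sections with the prescribed values on $\Sigma$. So over $J\setminus T$, the map $a$ is a bundle of affine spaces of dimension $g-1$. (If $g=0$, then $J\setminus T$ is empty.)

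Residues identify $T$ with $\mathbb G_m^s/\mathbb G_m$. Under the identification of homology groups, its $j$-th coordinate circle is the loop around the $j$-th point of $\Sigma$. So $L_J|_T$ has monodromies $\zeta_j\neq1$, and $H_c^*(T,L_J)=0$. Thus $H_c^*(J\setminus T,L_J)=0$, which gives (3.1).

Suppose $s=0$. Then $T$ is a point, so $H_c^*(J\setminus T,L_J)$ lies in degree $1$. Over $J\setminus T$, the map $a$ is a $\mathbb P^{g-2}$-bundle. Hence $H_c^*(U^{(d)}\setminus P,L^{(d)})$ lies in odd degrees. As $d$ is even, (3.1) follows.

By (3.1), the restriction $\xi|_P$ is nonzero.

*Step 2: the cycle.* If $s>0$, then $P$ is the space of logarithmic forms with all residues nonzero, modulo scalars. The residue map $P\to B$ is a bundle of affine spaces of dimension $g$, and $L^{(d)}|_P$ is the pullback of $\mathcal K_\zeta$. Put $e=\dim P=g+s-2$.

If $s=0$, then $P=|K_C|=\mathbb P^{g-1}$ and $L^{(d)}|_P$ is trivial. In this case put $e=g-1$, let $B$, $X$ and $X^\circ$ be a point, and put $\mathcal K_\zeta=\mathbb C$ and $\Phi_\zeta=\mathbf 1$.

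In both cases, Poincaré duality on $P$ gives a class $\beta\in H^{2e-d}(B,\mathcal K_\zeta^{-1})$ with $\int_P\xi\cup\beta\ne0$.

Choose an irreducible component $Z^\circ$ of
$$\widetilde U^d\times_{U^{(d)}}P\times_BX^\circ$$
that dominates $P$. It is finite over $P$ and closed in $\widetilde U^d\times X$. Let $Z$ be its closure in $\widetilde C^d\times X$.

The pullback of $\xi$ to $\widetilde U^d$ has compact support. It defines a class $\bar\xi\in H^d(\widetilde C^d)$ in the realization of $\det h^1(C,L)$. The pullback of $\beta$ extends to a class $\bar\beta$ on $X$ in the realization of $\Phi_\zeta$.

On $Z^\circ$, the local system $L^{(d)}$ has two trivializations, one from $\widetilde U^d$ and one from $X^\circ$. Since $Z^\circ$ is connected, they differ by a nonzero constant $c$. Therefore
$$\int_Z\bar\xi\cup\bar\beta=c\,\deg(Z^\circ/P)\int_P\xi\cup\beta\ne0.$$
So $Z$ defines a nonzero morphism $\det h^1(C,L)\otimes\Phi_\zeta\to\mathbf 1(-e)$. It is an isomorphism, since both sides have rank one. ∎

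### Proof of Theorem C

By Brauer's theorem, there are subgroups $G_k\subset G$, one-dimensional characters $\chi_k$ of $G_k$, and integers $n_k$ such that
$$[V]=\sum_kn_k\,[\operatorname{Ind}_{G_k}^G\chi_k].$$
Let $L_k$ be the rank one local system that $\chi_k$ defines on an open subset of $Y/G_k$, extended over the points where its monodromy is trivial. Frobenius reciprocity gives
$$h^1(Y,\operatorname{Ind}_{G_k}^G\chi_k)\cong h^1(Y/G_k,L_k).$$
Move the negative terms to the other side, take determinants, and cancel invertible objects. This gives
$$\det h^1(Y,V)\cong\bigotimes_k\big(\det h^1(Y/G_k,L_k)\big)^{\otimes n_k}.$$

Consider a branch point of $Y\to Y/G$ with local monodromy $\gamma$. The points of $Y/G_k$ above it, their ramification indices, and the local monodromies of $L_k$ are determined by the action of $\gamma$ on $G/G_k$ and by $\chi_k$. Riemann–Hurwitz then determines the genus of $Y/G_k$. Also, $L_k$ is trivial exactly when $\chi_k$ is.

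Proposition 3.1 now gives the first two assertions. If the action is free, every $L_k$ is unramified, so every factor is a Tate motive. ∎

## 4. A lower bound for the rank of the period map

Let $(V,h)$ be a positive definite Hermitian space over $K$. Let $g_1,\dots,g_b$ be nontrivial isometries with $g_1\cdots g_b=1$. Assume that they generate a finite group $G$ and that $V^G=0$.

Take real points $p_1<\dots<p_b$ and standard loops $\gamma_j$ around them, with $\gamma_1\cdots\gamma_b=1$. For an interval $I\subset\{1,\dots,b\}$, the ordered product $\gamma_I=\prod_{j\in I}\gamma_j$ is freely homotopic to a circle enclosing the $p_j$ with $j\in I$. Put $g_I=\prod_{j\in I}g_j$.

Let $Y\to\mathbb P^1$ be the connected $G$-cover with monodromy $\gamma_j\mapsto g_j$, and put
$$H=(H^1(Y,\mathbb Q)\otimes_{\mathbb Q}V)^G.$$
The cup product and $h$ define a skew-Hermitian form $\langle\,,\rangle$ on $H$. The form $i\langle\,,\rangle$ is positive on $F=(H^{1,0}(Y)\otimes V_{\mathbb C})^G$ and negative on $F^\perp=(H^{0,1}(Y)\otimes V_{\mathbb C})^G$.

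The Hodge structure $H$ defines an abelian variety $A$ with an action of $K$, which we call the *Prym variety* of the cover. Morphisms of Hodge structures of weight one are algebraic, so
$$h^1(A)_K\cong h^1(Y,V_{\mathbb C}).\tag{4.1}$$

We can also write $H=H^1(\Gamma,V)$, where $\Gamma$ is the orbifold fundamental group of the base. A cocycle $u$ is given by vectors $u(\gamma_j)\in(1-g_j)V$ satisfying
$$\sum_jg_1\cdots g_{j-1}\,u(\gamma_j)=0.$$
Since $V^G=0$, this gives
$$\dim_KH=\sum_j\operatorname{rank}(1-g_j)-2\dim_KV.\tag{4.2}$$

Let $\operatorname{pr}_I$ be the orthogonal projection onto the fixed space of $g_I$. It kills $u(\gamma_I)$ when $u$ is a coboundary. So
$$q_I(u)=\|\operatorname{pr}_Iu(\gamma_I)\|^2$$
is a Hermitian form on $H_{\mathbb C}$, defined over $K$.

**Proposition 4.1.** *Suppose $\dim_KH=2n$. Let $\mathcal I$ be a set of intervals, any two of which are nested or disjoint. Let $R$ be an $n$-dimensional space of $V_{\mathbb C}$-valued cocycles. Suppose that on $R$ the forms $q_I$, $I\in\mathcal I$, are linearly independent and have positive definite sum.*

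*Then $H$ is split. Moreover, $D(H)$ contains a locally closed complex submanifold $Z$ of dimension $|\mathcal I|$ such that every $A_F$ with $F\in Z$ is the Prym variety of a $G$-cover of $\mathbb P^1$ with local monodromies $g_1,\dots,g_b$.*

*Proof.* *The family.* Choose round discs $D_I$, nested or disjoint like the intervals, such that $D_I$ contains exactly the $p_j$ with $j\in I$. Let $z=(z_I)$ range over a product of upper half-planes.

Starting with the smallest discs, rescale the contents of each $D_I$ about its centre by $e^{2\pi iz_I}$. This gives $b$ distinct points depending holomorphically on $z$. We obtain a holomorphic family of $G$-covers $Y_z$ over a simply connected base, and a holomorphic period map $z\mapsto F(z)\subset H_{\mathbb C}$.

*Monodromy.* Increasing $z_I$ by $1$ performs a Dehn twist about $\partial D_I$. Let $m=|G|$, and let $m_I$ be the order of $g_I$. The $m$-th power of the twist lifts to $Y$. The lift is the product of the $(m/m_I)$-th powers of the twists about the components $c$ of the preimage of $\partial D_I$.

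Let $e_I$ be the $I$-th coordinate vector. By the Picard–Lefschetz formula, $F(z+me_I)=(1+N_I)F(z)$, where
$$N_I\alpha=\pm\frac m{m_I}\sum_c\operatorname{PD}(c)\otimes\alpha(c),\qquad \alpha(c)\in V.$$
Suppose $\alpha$ is represented by the cocycle $u$. For one component $c$ we have
$$\alpha(c)=u(\gamma_I^{m_I})=m_I\operatorname{pr}_Iu(\gamma_I).$$
The values on the other components are $G$-translates of this vector. Hence
$$\langle N_I\alpha,\alpha\rangle=c_I\,q_I(\alpha)\qquad\text{with }c_I\in\mathbb Q^\times.$$

The curves $c$, for all $I$ together, are disjoint. So $W=\sum_IN_IH$ is isotropic. Its orthogonal complement is the common kernel of the $q_I$. By hypothesis, $R$ injects into $(H/W^\perp)_{\mathbb C}$. Thus $\dim W=n$, $W=W^\perp$, and $H$ is split.

*Asymptotics.* Choose an isotropic complement $W'$ to $W$. Since $F(z)$ is positive, it is the graph of a linear map $\phi_z:W'_{\mathbb C}\to W_{\mathbb C}$. Define a sesquilinear form on $W'_{\mathbb C}$ by $\tau_z(v,w)=\langle\phi_zv,w\rangle$. It depends holomorphically on $z$ and satisfies
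$$\operatorname{Im}\tau_z(v,v)<0\quad(v\ne0),\qquad\tau_{z+me_I}=\tau_z+c_Iq_I.$$

Fix a nonzero $v\in W'$. Choose an integer $k>0$ such that all the numbers $kc_Iq_I(v)$ are integers. Then $\exp(-2\pi ik\,\tau_z(v,v))$ is a bounded, nowhere vanishing holomorphic function of the variables $t_I=e^{2\pi iz_I/m}$ on a product of punctured discs.

This function extends to the polydisc, and its zeros lie on the coordinate hyperplanes. So it is a monomial times a unit. It follows that
$$\tau_z(v,v)=\sum_I\frac{c_Iq_I(v)}m\,z_I+f_v(t),$$
with $f_v$ holomorphic on the whole polydisc.

By polarization, $\partial\tau_z/\partial z_I$ tends to $c_Iq_I/m$ as all the $\operatorname{Im}z_J$ tend to infinity. Hermitian forms that are independent over $\mathbb R$ are independent over $\mathbb C$. So the period map is an immersion near some point. Let $Z$ be the image of a small neighbourhood of that point. ∎

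## 5. Two covers

For $r\in V$ with $h(r,r)=2$, let $\sigma_r(v)=v-h(v,r)r$ be the reflection in $r$. By *the pair $r$* we mean two consecutive entries $\sigma_r,\sigma_r$ in the tuple $(g_j)$.

A cocycle has *value $xr$* on this pair if it takes the values $xr$ and $0$ on the two loops. Each pair has trivial total monodromy. So if $I$ is a union of pairs, then $q_I$ is the squared norm of the sum of the values.

To compute the span of a set of Hermitian forms, we compute its annihilator. A real linear functional on Hermitian forms in variables $y_j$ is a Hermitian matrix $M$, acting by $y_j\bar y_k\mapsto M_{jk}$.

### 5.1. An open set for $\mathbb Q(\sqrt{-3})$

Put $\omega=e^{2\pi i/3}$, $\eta=e^{\pi i/3}$ and $\theta=\omega-\bar\omega$. Let $V=K^6$, with orthonormal basis $e_j$ for $j\in\mathbb Z/5$, together with $e_\infty$. For $j\in\mathbb Z/5$ define
$$r_j=e_j-e_\infty,\qquad s_j=\theta^{-1}\big(\omega e_j+\omega e_{j+1}+e_{j+2}+e_{j+3}+e_{j+4}+\bar\omega e_\infty\big).$$
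These ten vectors have norm $2$, and their other inner products are
$$h(r_j,r_k)=1\ \ (j\ne k),\qquad h(s_j,s_{j\pm1})=1,\qquad h(s_j,s_{j\pm2})=0,$$
$$h(s_j,r_k)=\begin{cases}1&k\in\{j,j+1\},\\ \bar\eta&\text{otherwise.}\end{cases}$$

The vectors span $V$: the $r_j$ span the hyperplane of coordinate sum zero, and $s_0$ is not in it. Their reflections preserve their $\mathbb Z[\omega]$-span, which is a positive definite lattice. So the reflections generate a finite group $G$, and $V^G=0$.

(These vectors are roots of the Coxeter–Todd lattice, whose automorphism group is Mitchell's group $G_{34}$. We do not need this fact.)

Take the tuple of $20$ reflections formed by the pairs
$$s_0,r_0,\ s_1,r_1,\ \dots,\ s_4,r_4.$$
By (4.2), $\dim_KH=20-12=8$.

**Lemma 5.1.** *Proposition 4.1 applies with $n=4$ and $|\mathcal I|=16$.*

*Proof.* Since $(\omega-1)/\theta=\eta$, the vector $s_j-\eta(e_j+e_{j+1})$ does not depend on $j$. Let
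$$R=\Big\{y\in\mathbb C^{\mathbb Z/5}:\sum y_j=0\Big\},\qquad x_j=\eta(y_j+y_{j-1}).$$
For $y\in R$ we then have $\sum y_js_j=\sum x_jr_j$. So there is a cocycle with value $y_js_j$ on the pair $s_j$ and value $-x_jr_j$ on the pair $r_j$. Put
$$v_j=y_js_j-x_jr_j=y_j(s_j-\eta r_j)-y_{j-1}\,\eta r_j.$$

Let $\mathcal I$ consist of the ten pairs, the five blocks $(s_j,r_j)$, and the union of the blocks $j=0$ and $j=1$. Up to positive constants, the sixteen forms are
$$|y_j|^2,\qquad|y_j+y_{j-1}|^2,\qquad\|v_j\|^2,\qquad\|v_0+v_1\|^2.$$
Their sum is positive definite on $R$.

Let $M$ annihilate them. As a functional on forms on $R$, it is a Hermitian $5\times5$ matrix with zero row sums.

The first ten forms give $M_{jj}=0$ and $\operatorname{Re}M_{j,j-1}=0$. Next,
$$\|v_j\|^2=2|y_j|^2+2|x_j|^2-2\operatorname{Re}(y_j\bar x_j)$$
gives $\operatorname{Re}(\bar\eta M_{j,j-1})=0$. Hence $M_{j,j-1}=0$.

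Put $w_j=M_{j,j+2}$. The row sums give $w_j=-\bar w_{j-2}$. Going around the cycle of length five shows that all the $w_j$ equal one purely imaginary number $w$.

Finally, $M$ kills $\operatorname{Re}h(v_0,v_1)$. The only monomial in $h(v_0,v_1)$ not already killed is $y_4\bar y_1$. Its coefficient is
$$h(-\eta r_0,\ s_1-\eta r_1)=-\eta^2+1=1-\omega.$$
So $\operatorname{Re}((1-\omega)w)=0$. As $1-\omega$ is not real, $w=0$, and hence $M=0$.

The sixteen forms therefore span the 16-dimensional space of Hermitian forms on $R$. So they are independent. ∎

### 5.2. A hypersurface for $\mathbb Q(i)$

On $K^4$, with coordinates $z_0,\dots,z_3$, put $\kappa(z,w)=\frac12\sum z_l\bar w_l$. Consider the vectors
$$\begin{aligned}a_1&=(0,2,0,0),&a_2&=(1+i,1+i,0,0),\\ b_1&=(0,0,2,0),&b_2&=(0,0,1+i,1+i),\\ r_1&=(2,0,0,0),&r_2&=(1,i,1,i),\\ r_3&=(1,1,1,1),&r_4&=(1+i,0,0,1+i).\end{aligned}$$
They are roots of the Gaussian form of $E_8$. Each has norm $2$, and $\kappa$ takes values in $\mathbb Z[i]$ on their $\mathbb Z[i]$-span $\Lambda$. The $r_j$ form a basis of $K^4$, and
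$$\kappa(a_1,a_2)=\kappa(b_1,b_2)=1-i,\qquad\operatorname{Re}\kappa(r_j,r_l)=1\quad(j\ne l).$$

Let $V=K^4\oplus K^4$, with $h$ equal to $\frac14$ of the standard form. For $z\in K^4$ put $\hat z=(z,\bar z)$. Then $h(\hat z,\hat w)=\operatorname{Re}\kappa(z,w)$.

Let $\iota$ act by $+1$ on the first summand of $V$ and by $-1$ on the second. Then $\iota\hat z=-i\,\widehat{(iz)}$. So the $\mathbb Z[i]$-span of $\{\hat z:z\in\Lambda\}$ is a lattice in $V$ preserved by $\iota$ and by the reflections in the eight vectors $\hat a_j,\hat b_j,\hat r_j$.

These isometries therefore generate a finite group $G$. A vector fixed by $G$ lies in the first summand and is orthogonal to all the $\hat r_j$. Hence $V^G=0$.

Take the tuple of length $18$ consisting of $\iota$, then the pairs
$$\hat a_1,\hat a_2,\ \hat r_1,\hat r_2,\hat r_3,\hat r_4,\ \hat b_1,\hat b_2,$$
and then $\iota$ again. By (4.2), $\dim_KH=(4+16+4)-16=8$.

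**Lemma 5.2.** *Proposition 4.1 applies with $n=4$ and $|\mathcal I|=15$.*

*Proof.* For $x\in R=\mathbb C^4$, put $z=\sum x_jr_j$. Explicitly,
$$\begin{aligned}z_0&=2x_1+x_2+x_3+(1+i)x_4,&z_1&=ix_2+x_3,\\ z_2&=x_2+x_3,&z_3&=ix_2+x_3+(1+i)x_4.\end{aligned}$$
Define $\alpha_j$ and $\beta_j$ by
$$\alpha_1a_1+\alpha_2a_2=-(z_0,z_1,0,0),\qquad\beta_1b_1+\beta_2b_2=-(0,0,z_2,z_3).$$

Give the pairs the values $\alpha_j\hat a_j$, $x_j\hat r_j$ and $\beta_j\hat b_j$. Their sum $S$ has first component zero, so it lies in $(1-\iota)V_{\mathbb C}$. Setting $u(\gamma_1)=0$ and $u(\gamma_{18})=-S$ gives a cocycle.

Let $\mathcal I$ consist of the eight pairs and the seven intervals
$$(a_1a_2),\ (\iota\,a_1a_2),\quad(b_1b_2),\ (b_1b_2\,\iota),\quad(r_1r_2),\ (r_3r_4),\ (r_1r_2r_3r_4).$$
The forms include the $2|x_j|^2$, so their sum is positive definite.

The pairs $a_1,a_2$ and the first two intervals give, after taking linear combinations,
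$$|\alpha_1|^2,\quad|\alpha_2|^2,\quad\operatorname{Re}(\alpha_1\bar\alpha_2),\quad\operatorname{Re}((1-i)\alpha_1\bar\alpha_2).$$
These span all Hermitian forms in $z_0,z_1$. In the same way we get all Hermitian forms in $z_2,z_3$. The remaining seven forms span the same space as
$$|x_j|^2,\qquad\operatorname{Re}(x_1\bar x_2),\qquad\operatorname{Re}(x_3\bar x_4),\qquad\operatorname{Re}\sum_{j<l}x_j\bar x_l.$$

Let $M$, written in the variables $x_j$, annihilate all fifteen forms. Then $M_{jj}=0$ and $\operatorname{Re}M_{12}=\operatorname{Re}M_{34}=0$. Write $M_{12}=it$ with $t$ real. We apply $M$ to the following expressions in turn.

| Expression | Consequence |
|---|---|
| $z_1\bar z_1$ and $z_2\bar z_2$ | $\operatorname{Re}(iM_{23})=\operatorname{Re}M_{23}=0$, so $M_{23}=0$ |
| $z_2\bar z_3$ | $M_{24}=-M_{34}$ |
| $z_3\bar z_3$ | $\operatorname{Re}((1-i)^2M_{34})=0$, so $M_{34}=M_{24}=0$ |
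| $z_0\bar z_1$ | $M_{13}=iM_{12}=-t$ |
| $\operatorname{Re}\sum_{j<l}x_j\bar x_l$ | $\operatorname{Re}M_{14}=t$ |
| $z_0\bar z_0$ | $-t+\operatorname{Re}M_{14}+\operatorname{Im}M_{14}=0$, so $M_{14}=t$ |

So $M$ is determined by $t$. The annihilator has dimension at most one in a space of dimension $16$. Hence the fifteen forms are independent. ∎

## 6. Proof of Theorem A

Let $K$ be $\mathbb Q(\sqrt{-3})$ or $\mathbb Q(i)$. Sections 4 and 5 give a split space $H$ of dimension $8$ and a nonempty locally closed submanifold $Z\subset D=D(H)$. It is open in the first case and has codimension one in the second.

By (4.1) and Theorem C, there is a single motive $\delta_0$ such that
$$\delta(A_F)\cong\delta_0\qquad\text{for all }F\in Z.\tag{6.1}$$

**Lemma 6.1.** *For every nonempty locally closed smooth complex curve $\Delta\subset D$, there is $\gamma\in U(H)$ such that $\gamma\Delta$ meets $Z$. If $Z$ is open, every $U(H)$-orbit meets $Z$.*

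*Proof.* The real group $U(4,4)$ acts transitively on $D$. The stabilizer $U(4)\times U(4)$ of a point acts irreducibly on its tangent space, the space of $4\times4$ matrices. So some element of $U(4,4)$ moves $\Delta$ to meet $Z$ transversally.

A transversal intersection persists under small perturbations. The rational group $U(H)$ is dense in $U(4,4)$, by the Cayley transform. This proves the first assertion. The second follows from transitivity and density. ∎

*Sixfolds.* Let $A$ be any sixfold of Weil type for $K$, given by a space $H_A$ and a point $F_A\in D(H_A)$. Its Hermitian form has signature $(3,3)$, so its determinant $c$ is negative.

Let $H'$ be the plane with Hermitian form $\operatorname{diag}(1,c)$. Then $H_A\oplus H'$ has signature $(4,4)$ and determinant $c^2$, which is a norm. By Landherr's theorem, $H_A\oplus H'\cong H$.

Apply Lemma 6.1 to the curve
$$\Delta=\{F_A\oplus F':F'\in D(H')\}.$$
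We obtain an abelian surface $B$ of Weil type such that $A\times B$ is $K$-linearly isogenous to some $A_F$ with $F\in Z$. By (W2), (W3) and (6.1),
$$\delta(A)\cong\delta(A\times B)\cong\delta_0.$$

This holds for every sixfold of Weil type for $K$. Apply it to the cube of a surface of Weil type. Then (W2) and (W3) give $\delta_0\cong\mathbf 1$. So $\delta(A)\cong\mathbf 1$ for every sixfold $A$, and (W1) proves part (2).

*Eightfolds.* Let $K=\mathbb Q(\sqrt{-3})$, so that $Z$ is open. Every split eightfold $A$ comes from a point of $D$. By Lemma 6.1, it is $K$-linearly isogenous to some $A_F$ with $F\in Z$. Hence $\delta(A)\cong\delta_0\cong\mathbf 1$, which proves part (1). ∎

The proof also shows that every split Weil eightfold for $\mathbb Q(\sqrt{-3})$ is isogenous to the Prym variety of a cover of $\mathbb P^1$ branched at twenty points.

## 7. The corollaries

### Proof of Corollary B

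Let $\operatorname{End}^0(A)=K$, and let $E$ be the realization of $h^1(A)_K$. Then $H^1(A,\mathbb C)=E\oplus E^\vee$. Let $\mathfrak g\subset\mathfrak{gl}(E)$ be the complexified Lie algebra of the Hodge group, and let $\mathfrak s$ be its derived algebra.

Because the endomorphism algebra is exactly $K$, the $\mathfrak g$-module $E$ is irreducible and not self-dual. The algebra $\mathfrak g$ contains the Hodge operator $J$, with eigenvalues $1$ and $-1$ of multiplicities $p$ and $q$. Both multiplicities are nonzero, since otherwise $\mathfrak g$ would consist of scalars.

The module $E$ is also irreducible and not self-dual for $\mathfrak s$. Indeed, if $p=q$, then $\mathfrak g$ is traceless, so $\mathfrak g=\mathfrak s$. If $p\ne q$, the eigenvalues of the traceless part of $J$ are not symmetric about zero.

Up to duality, the faithful irreducible non-self-dual modules of dimension $6$ or $8$ of semisimple Lie algebras are:

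* the standard modules of $\mathfrak{sl}_6$ and $\mathfrak{sl}_8$;
* the symmetric square for $\mathfrak{sl}_3$;
* the tensor products of the standard modules for $\mathfrak{sl}_2\times\mathfrak{sl}_3$ and $\mathfrak{sl}_2\times\mathfrak{sl}_4$.

In the last three cases no two simple factors are isomorphic, so each factor is defined over $\mathbb Q$. By minimality of the Hodge group, $J$ has a nonzero component in each factor. It then has at least three eigenvalues, which is impossible.

So $\mathfrak g=\mathfrak{sl}(E)$ if $p=q$, and $\mathfrak g=\mathfrak{gl}(E)$ otherwise. By the first fundamental theorem of invariant theory, the invariant tensors are generated by the pairing of $E$ with $E^\vee$ and, when $p=q$, the two determinants. The pairing comes from a polarization. The determinants are algebraic by Theorem A. Hence all Hodge classes on powers of $A$ are algebraic. ∎

### Proof of Corollary D

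Under either hypothesis, Landesman, Litt and Sawin [LLS, Corollary 1.10] prove that the Mumford–Tate group of $H^1(Y)$ contains the commutator subgroup $S$ of the centralizer of $G$ in $\operatorname{Sp}(H^1(Y))$.

Over $\mathbb C$, the group $S$ is a product of special linear, symplectic and special orthogonal groups. They act on the spaces $(H^1(Y)\otimes V)^G$, for $V$ irreducible. By the first fundamental theorem, the $S$-invariant tensors are generated by the cup product pairings and the determinants of these spaces.

Consequently, for each $k$ there is a morphism $N\to h(Y^k)$ with image $H^*(Y^k)^S$, where $N$ is a direct sum of Tate twists of tensor products of motives $\det h^1(Y,V)$. This image contains all Hodge classes.

In the étale case, Theorem C shows that $N$ is a sum of Tate motives. So the image consists of algebraic classes.

In the branched case, Theorem C places $N$ in the category generated by the Jacobians of Fermat curves, which have complex multiplication. The Mumford–Tate group is reductive, so each Hodge class in the image lifts to a complex combination of Hodge classes of $N$. These are algebraic by [O1]. ∎

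## References

* [ADFIO] V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega, *The uniformization of the moduli space of principally polarized abelian 6-folds*, J. reine angew. Math. 761 (2020).
* [Bl] S. Bloch, *Semi-regularity and de Rham cohomology*, Invent. Math. 17 (1972).
* [BF] R.-O. Buchweitz, H. Flenner, *A semiregularity map for modules and applications to deformations*, Compositio Math. 137 (2003).
* [D1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. 349 (1973).
* [D2] P. Deligne, *Hodge cycles on abelian varieties*, Lecture Notes in Math. 900 (1982).
* [vG] B. van Geemen, *An introduction to the Hodge conjecture for abelian varieties*, Lecture Notes in Math. 1594 (1994).
* [J] U. Jannsen, *Motives, numerical equivalence, and semi-simplicity*, Invent. Math. 107 (1992).
* [K] K. Koike, *Algebraicity of some Weil Hodge classes*, Canad. Math. Bull. 47 (2004).
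* [LLS] A. Landesman, D. Litt, W. Sawin, *Big monodromy for higher Prym representations*, arXiv:2401.13906.
* [LS] Y. Lekili, N. Sheridan, *Rigidity, flexibility, and a sign error*, arXiv:2610.30976.
* [Li] D. Lieberman, *Numerical and homological equivalence of algebraic cycles on Hodge manifolds*, Amer. J. Math. 90 (1968).
* [Ma] E. Markman, *Cycles on abelian 2n-folds of Weil type from secant sheaves on abelian n-folds*, arXiv:2502.03415; survey in arXiv:2509.23403.
* [Mi] J. S. Milne, *On the Hodge, Tate, and standard conjectures for abelian varieties*, arXiv:2612.32557.
* [O1] OpenAI, *The rational Hodge conjecture for CM abelian varieties*, preprint (2026), github.com/openai/math.
* [O2] OpenAI, *Weil classes and Hodge classes on abelian powers*, preprint (2026), ibid.
* [O3] OpenAI, *Algebraicity of Weil classes on split abelian eightfolds*, preprint (2026), ibid.
* [PZ] D. Patel, Y. Zhang, *Algebraicity of Hodge classes on some generalized Prym varieties*, arXiv:2506.13729.
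* [S1] C. Schoen, *Hodge classes on self-products of a variety with an automorphism*, Compositio Math. 65 (1988).
* [S2] C. Schoen, Addendum to [S1], Compositio Math. 114 (1998).
* [Se] J.-P. Serre, *Algebraic Groups and Class Fields*, Springer (1988).
* [SK] T. Shioda, T. Katsura, *On Fermat varieties*, Tôhoku Math. J. 31 (1979).
* [W] A. Weil, *Abelian varieties and the Hodge ring* (1977), Collected Papers III.
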